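\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{microtype}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}%
  \z@{.5\linespacing\@plus.7\linespacing}{.25\linespacing}%
  {\normalfont\bfseries}}
\makeatother

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cW}{\mathcal W}
\newcommand{\cC}{\mathcal C}
\newcommand{\reg}{\mathrm{reg}}
\DeclareMathOperator{\Ric}{Ric}
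\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sym}{Sym}

\title{Optimal Bounds for Chains of Rational Curves\\
on Fano Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that any two points of a complex Fano manifold of dimension $n$
are joined by a chain of rational curves of total anticanonical degree at
most $2n$. If $\Ric(\omega)\geq\kappa\omega$, the chain has area at most
$4\pi n/\kappa$. Both bounds are optimal in every dimension. More
generally, subvarieties without a common point are connected by rational
curves whose total degree is at most the sum of the codimensions. The
curves appear as a bubble when the source points carrying the incidence
conditions collide. The same construction gives the relative sphere
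theorem of Du, Guo, and Xie with the optimal constant. We also lower the
doubly exponential volume bound of Koll\'ar, Miyaoka, and Mori to
$(n+1)^{2n^2}$, which is optimal up to a logarithmic factor in the
exponent.
\end{abstract}
\maketitle
\pagestyle{plain}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{The quantitative connecting problem}

We determine how much area is needed to connect prescribed subvarieties
of a Fano manifold by rational curves. Throughout, a Fano manifold is a
connected complex projective manifold $X$ of dimension $n\geq1$ with
$-K_X$ ample, and the \emph{degree} of a curve $C\subset X$ is
$\deg C=-K_X\cdot C$. By Yau's theorem~\cite{Yau1978}, $X$ carries
K\"ahler metrics with
\begin{equation}\label{eq:ricci}
 \Ric(\omega)\geq\kappa\omega,\qquad\kappa>0.
\end{equation}
The Ricci form represents $2\pi c_1(X)$, so for every such metric
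\begin{equation}\label{eq:area-degree}
 \int_C\omega\leq\frac{2\pi}{\kappa}\deg C.
\end{equation}

For one incidence condition the answer is classical. Mori's
bend-and-break method~\cite{Mori1979} gives a rational curve of degree at
most $n+1$ through each point. Du, Guo, and Xie~\cite{DGX} recently found
an analytic construction by deforming holomorphic disks. Their main
theorem concerns a compact fiber $F$ of a local holomorphic submersion.
It gives a sphere of area at most $2\pi(n+1)/\kappa$ that meets $F$ and
leaves it. The constant $n+1$ has also been obtained in the Miyaoka--Mori
theorem, by Jovinelly, Lehmann, and Riedl~\cite{JLR1} for projective
varieties and by Li, Sun, Wang, and Zhou~\cite{LSWZ} for compact K\"ahler
pairs. These results prescribe where the curve starts, but not where it
goes.

The two-point problem was raised by Yau~\cite[p.~44]{Yau1982} for
manifolds of positive Ricci curvature. Campana~\cite{Campana} and
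Koll\'ar, Miyaoka, and Mori~\cite{KMMFano} proved that connecting chains
of rational curves exist. For Picard number one, total degree $n(n+1)$
suffices; see~\cite{Nadel} and~\cite[Chapter~5]{Debarre}, and
see~\cite{HwangKebekus} for refinements. For arbitrary Picard number, the
best bounds known to us are those of~\cite{KMMFano}; see
also~\cite[Chapter~5]{Debarre}. They give chains of total degree at most
$(2^n-1)(n+1)$, and irreducible rational curves through two general
points of degree at most
\begin{equation}\label{eq:KMM}
 d(n)=3(2^n-1)(n+1)^{(n+1)(2^n-1)}.
\end{equation}
The resulting inequality $(-K_X)^n\leq d(n)^n$ is the basis of their
boundedness theorem.

\subsection{Main results}

Subvarieties of $X$ are understood to be closed, irreducible, and
nonempty. The main theorem bounds the cost of connecting them by the
number of conditions that they impose.

\begin{theorem}\label{thm:main}
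Let $X$ be a Fano manifold, and let $Z_1,\ldots,Z_r\subset X$ be
subvarieties with $Z_1\cap\cdots\cap Z_r=\varnothing$. Then there is a
connected union $C\subset X$ of finitely many rational curves such that
\[
 C\cap Z_i\neq\varnothing\quad(1\leq i\leq r),\qquad
 -K_X\cdot C\leq\sum_{i=1}^r\codim Z_i.
\]
In particular, $\int_C\omega\leq(2\pi/\kappa)\sum_i\codim Z_i$ for every
metric satisfying \eqref{eq:ricci}.
\end{theorem}

For $r=2$ both bounds are attained for every $n$ and every pair of
codimensions. For $r$ points they are attained whenever $r-1$ divides
$n$ (Remark~\ref{rem:sharp}). The case of two points is the optimal
quantitative answer to Yau's question.

\begin{theorem}\label{thm:two-points}
Any two distinct points of a Fano manifold of dimension $n$ are joined by
a chain of rational curves $C_1,\ldots,C_\ell$ with
\[
 \sum_{i=1}^\ell(-K_X\cdot C_i)\leq2n,\qquad\text{and hence}\qquad
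 \sum_{i=1}^\ell\int_{C_i}\omega\leq\frac{4\pi n}{\kappa}
\]
for every metric satisfying \eqref{eq:ricci}. Neither bound can be
lowered in any dimension.
\end{theorem}

Theorem~\ref{thm:main} contains~\cite[Theorem~1.1]{DGX}. Take for $Z_1$ a
component of the fiber $F$, and for $Z_2$ a component of a general linear
section of codimension $\dim F+1$. The codimensions add up to $n+1$, and
some component of $C$ meets $F$ without lying in $F$. A variant of the
construction replaces $n$ by the codimension of $F$ and removes the
submersion hypothesis.

\begin{theorem}\label{thm:fiber}
Let $X$ be a Fano manifold, let $N\subset X$ be open in the Euclidean
topology, and let $q:N\to Y$ be a holomorphic map to a complex manifold.
Suppose that $F=q^{-1}(y_0)$ is compact, nonempty, and different from
$X$, and put $k=n-\dim F$, so that $k\leq\dim Y$. Then there is a
rational curve $C\subset X$ with
\[
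 C\cap F\neq\varnothing,\qquad C\not\subset F,\qquad
 -K_X\cdot C\leq k+1.
\]
Under \eqref{eq:ricci}, its area is at most $2\pi(k+1)/\kappa$. Both
bounds are optimal for all $1\leq k\leq n$.
\end{theorem}

For general fibers of almost holomorphic fibrations, the bound $k+1$ also
follows from classical bend-and-break; compare~\cite{KMMFano,ACO}.

One may ask for a single rational curve of degree at most $2n$ through
two general points. This is false in general. The next theorem determines
the correct growth up to a logarithmic factor in the exponent. A map
$f:\PP^1\to X$ is \emph{very free} if $f^*T_X$ is ample; its deformations
then pass through two general points.

\begin{theorem}\label{thm:volume}
Through every point of a Fano manifold of dimension $n$ there is a very
free rational curve of degree at most $(n+1)^{2n}$, and
\[
 (-K_X)^n\leq(n+1)^{2n^2}.
\]
For every $n$ there is a Fano manifold of dimension $n$ with
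$(-K_X)^n\geq2^{\lfloor n/2\rfloor^2}$ on which all very free rational
curves have degree at least $2^{\lfloor n/2\rfloor}$.
\end{theorem}

Thus the largest anticanonical volume of a Fano manifold of dimension $n$
is $\exp(n^{2+o(1)})$, whereas \eqref{eq:KMM} is doubly exponential.

Finally, Theorem~\ref{thm:main} extends to Kawamata log terminal (klt)
pairs.

\begin{theorem}\label{thm:klt}
Let $(X,\Delta)$ be a projective klt pair of dimension $n$, where
$\Delta$ is an effective $\Q$-divisor and $L=-(K_X+\Delta)$ is ample.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Let $Z_1,\ldots,Z_r$ be subvarieties without a common point, all
met by one very free rational curve contained in $X_\reg$. Then some
connected union $C$ of rational curves meets every $Z_i$ and satisfies
\[
 L\cdot C\leq\sum_{i=1}^r\bigl(\codim Z_i-\mult_{Z_i}\Delta\bigr).
\]
\item If $X_\reg$ contains a very free rational curve, then any $r\geq2$
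distinct points of $X$, singular or not, lie on a connected union $C$ of
rational curves with $L\cdot C\leq rn$.
\end{enumerate}
\end{theorem}

For smooth $X$ the hypotheses on very free curves are automatic, because
$X$ is rationally connected~\cite{Zhang}. According to a recent preprint
of Xu~\cite[Corollary~1.2]{Xu}, the hypothesis of (ii) holds for every
klt Fano variety. Granting that result, the degree bound $2n$ holds for
all klt Fano varieties. None of our proofs uses it.

We do not remove the logarithmic gap in Theorem~\ref{thm:volume}, and we
do not decide whether a single sphere of area at most $4\pi n/\kappa$
passes through two general points. The equality case of
Theorem~\ref{thm:two-points} is described only in part, in
Proposition~\ref{prop:equality}.

\subsection{The degeneration and its dimension count}

We start with maps $f:\PP^1\to X$ of some large, uncontrolled degree $d$
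that send fixed points $a_i\in\C$ into $Z_i$. They form a family of
dimension $d+n-c$, where $c=\sum_i\codim Z_i$. Replace $f(z)$ by $f(z/t)$
and let $t\to0$. The marked points $ta_i$ collide at the origin. Every
limit therefore consists of a principal map $g:\PP^1\to X$, a bubble
$C_0$ over $0$ that meets all the $Z_i$, and further bubbles $C_p$ over,
say, $b$ other points.

We take the limit of the whole family in the space of tuples of
polynomials. This space records $g$ and the positions of the bubbles, and
forgets the bubbles themselves. The limit still has dimension $d+n-c$.
One of its components contains all constant principal maps, so on that
component $g$ passes through a general point of $X$. Such maps depend on
at most $\deg g+n$ parameters. Hence
\[
 d+n-c\leq\deg g+n+b,\qquad
 d=\deg g+\deg C_0+\sum_{p\neq0}\deg C_p.
\]
Each $C_p$ has degree at least one, and so $\deg C_0\leq c$. The
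components of $C_0$ may be obstructed and may move in families of excess
dimension. This does no harm, since their deformations are never counted.

The compactification is the space of quasimaps, used by Drinfeld for flag
manifolds and, together with the scaling action, by
Givental~\cite{Givental}. For rational homogeneous spaces, the case $r=2$
of Theorem~\ref{thm:main} follows from the nonvanishing of quantum
products of Schubert classes, due to Fulton and Woodward~\cite{FW}.
Degenerations of curves with prescribed values or tangencies are used
in~\cite{JLR1,FJLR,JLR2} to break off rational curves of controlled
degree. In particular,~\cite[Theorem~3.3]{FJLR} combines such a
degeneration with a count on the principal component, when all rational
curves have degree greater than $n$. The derivative normalization in the
proof of Theorem~\ref{thm:fiber} is taken from~\cite{DGX}. The passage
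from chains to irreducible curves uses the comb smoothing of Koll\'ar,
Miyaoka, and Mori; the gain in Theorem~\ref{thm:volume} comes from the
shorter chains.

Rational connectedness of Fano manifolds is an input to our argument. It
has an analytic proof in~\cite{DGX}, and all the other steps take place
over $\C$.

\par\smallskip\noindent{\bfseries Plan of the paper.}\par\nobreak
\smallskip\noindent
Section~\ref{sec:construction} constructs the degeneration and proves
Theorems~\ref{thm:main}--\ref{thm:fiber}.
Sections~\ref{sec:volume} and~\ref{sec:klt} prove
Theorems~\ref{thm:volume} and~\ref{thm:klt}.
Section~\ref{sec:applications} treats manifolds of large pseudoindex and
the equality case.

\section{Construction of a connecting curve}\label{sec:construction}

\subsection{Families with prescribed values}

Open sets are Zariski open unless stated otherwise. Write
$\PP^1=\C\cup\{\infty\}$, with coordinate $z$. A \emph{family of maps} is
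an irreducible locally closed subset of $\Hom(\PP^1,X)$ with its reduced
structure, and $\ev_a(f)=f(a)$.

Let $X$ be a smooth quasi-projective variety of dimension $n$. For
$f:\PP^1\to X$ put $\deg f=\deg f^*T_X$. We call $f$ \emph{free} if
$f^*T_X$ is globally generated; constant maps are free in this sense. We
use the following standard facts~\cite[II.1.7, II.3.5]{Kollar}. The
tangent space of $\Hom(\PP^1,X)$ at $f$ is $H^0(f^*T_X)$. If
$H^1(f^*T_X(-k))=0$ for some $k\geq1$, then $\Hom(\PP^1,X)$ is smooth of
dimension $\deg f+n$ at $f$, and evaluation at any $k$ distinct points is
a smooth morphism to $X^k$ near $f$.

We also use that Fano manifolds are rationally
connected~\cite{Campana,KMMFano}, and that every finite subset of a
rationally connected complex projective manifold lies on a very free
rational curve~\cite{KMMRC}, \cite[IV.3.9]{Kollar}.

\begin{lemma}\label{lem:dominant}
Let $G$ be a family of maps to $X$ such that $\ev_\infty:G\to X$ is
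dominant. Then a general $g\in G$ is free, and $\dim G\leq\deg g+n$. If
moreover $\ev_0$ is constant on $G$, then a general $g\in G$ is very
free.
\end{lemma}

\begin{proof}
By generic smoothness, the subspace $T_gG\subset H^0(g^*T_X)$ generates
the fiber of $g^*T_X$ at $\infty$. A vector bundle on $\PP^1$ that is
generated by global sections at one point has no summand of negative
degree. Thus $g$ is free, and $\dim G\leq h^0(g^*T_X)=\deg g+n$. If
$\ev_0$ is constant, the sections in $T_gG$ vanish at $0$, and the same
argument applies to $g^*T_X(-1)$.
\end{proof}

\begin{lemma}\label{lem:initial}
Let $Z_1,\ldots,Z_r\subset X$ be subvarieties, all met by one very free
rational curve. There are distinct points $a_1=0,a_2,\ldots,a_r\in\C$ for
which the set
\[
 \bigl\{f\in\Hom(\PP^1,X):H^1(f^*T_X(-r-1))=0,\quad
 f(a_i)\in Z_i\ \ (1\leq i\leq r)\bigr\}
\]
is nonempty. If $W$ is an irreducible component of this set and $d$ is
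the degree of its members, then $\ev_\infty:W\to X$ is dominant and
\[
 \dim W=d+n-\sum_i\codim Z_i.
\]
\end{lemma}

\begin{proof}
Let $f_0$ be very free with $f_0(b_i)\in Z_i$. Compose $f_0$ with a
self-map of $\PP^1$ of degree $r$ that is unramified over the $b_i$.
Choose distinct preimages $a_i$ of the $b_i$, and a source coordinate in
which $a_1=0$ and all $a_i$ are finite. The pullback of $T_X$ now has
summands of degree at least $r$, so the set is nonempty.

On the open set where $H^1(f^*T_X(-r-1))=0$, evaluation at
$a_1,\ldots,a_r,\infty$ is smooth. Every component of the inverse image
of $Z_1\times\cdots\times Z_r\times X$ therefore has the stated dimension
and dominates this product.
\end{proof}

\subsection{Principal maps and bubbles}\label{subsec:bubbles}

In this subsection $X\subset\PP^m$ is any projective variety, and $W$ is
a family of maps to $X$ for which $\ev_\infty:W\to X$ is dominant. Put
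$e=\deg f^*\cO(1)$ for $f\in W$. Let $Q$ be the projective space of
nonzero tuples
\[
 s=[s_0:\cdots:s_m],\qquad s_j\in H^0(\PP^1,\cO(e)),
\]
and regard the $s_j$ as polynomials of degree at most $e$ in $z$. The
\emph{base divisor} $B_s$ is the divisor of common zeros of the $s_j$ on
$\PP^1$. Removing it gives the \emph{principal map}
$g_s:\PP^1\to\PP^m$. The pair $(g_s,B_s)$ determines $s$. Maps with
$\deg f^*\cO(1)=e$ are the tuples with $B_s=0$, so $W$ is locally closed
in $Q$.

For $t\in\C^*$ put $f^t(z)=f(z/t)$, and set
\[
 \cW=\{(f^t,t):f\in W,\ t\in\C^*\}\subset Q\times\C.
\]
This is a locally closed subset isomorphic to $W\times\C^*$. Let
$\overline\cW$ be its closure.

\begin{lemma}\label{lem:component}
There is an irreducible locally closed subset $V\subset Q$ with
$V\times\{0\}\subset\overline\cW$ and $\dim V=\dim W$ such that:
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
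\item for $s\in V$, the degree $l$ of $B_s$ is constant and
$\infty\notin\Supp B_s$;
\item $s\mapsto(g_s,B_s)$ is an injective morphism
$V\to\Hom(\PP^1,X)\times\Sym^l\PP^1$;
\item the morphism $V\to X$, $s\mapsto g_s(\infty)$, is dominant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $W_0\subset Q$ be the fiber of $\overline\cW$ over $0$. It is cut out
by the nonzero function $t$ on an irreducible variety of dimension
$\dim W+1$. Hence each of its components has dimension $\dim W$. Its
members satisfy the homogeneous equations of $X$, so their principal maps
take values in $X$.

Define $\epsilon:X\to Q$ by
$\epsilon([x_0:\cdots:x_m])=[x_0z^e:\cdots:x_mz^e]$. If $f\in W$ has
coordinates $\sum_kp_{jk}z^k$, then $f^t$ has coordinates
$\sum_kp_{jk}t^{e-k}z^k$. Thus
\[
 \lim_{t\to0}f^t=\epsilon(f(\infty)).
\]
Since $\ev_\infty(W)$ is dense, $W_0$ contains the irreducible set
$\epsilon(X)$. Choose a component $V'$ of $W_0$ that contains
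$\epsilon(X)$. On the open subset of $V'$ where $\infty\notin\Supp B_s$,
the map $s\mapsto g_s(\infty)$ is the morphism given by the coefficients
of $z^e$. This subset contains $\epsilon(X)$, and the morphism sends
$\epsilon(x)$ to $x$. It is therefore dominant, and it remains so on
every dense open subset of $V'$.

For each $l$, multiplication is an injective morphism to $Q$ from the
variety of pairs $(g,B)$ with $\deg g^*\cO(1)=e-l$ and $\deg B=l$. These
finitely many images cover $Q$. One of them contains a dense open subset
of $V'$, and in characteristic zero the inverse is a morphism on a
smaller dense open subset. Take $V$ to be a sufficiently small dense open
subset of $V'$.
\end{proof}

Fix $s\in V$. Choose a smooth curve $T$, a point $o\in T$, and a morphism
$\tau\mapsto(f_\tau,t(\tau))$ from $T$ to $\overline\cW$ that sends $o$
to $(s,0)$ and $T\setminus\{o\}$ into $\cW$. After shrinking $T$, it is
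given by a tuple $(s_0(z,\tau),\ldots,s_m(z,\tau))$. The common zero set
of this tuple is the finite set $\Supp B_s\times\{o\}$. Resolve the
rational map $\Phi:\PP^1\times T\dashrightarrow X$ that it defines by a
sequence of point blow-ups over $o$:
\[
 \mu:S\to\PP^1\times T,\qquad\Psi=\Phi\circ\mu:S\to X.
\]
We call these data a \emph{degeneration to $s$}. The fiber of $S$ over
$o$ is the divisor $\Gamma+\sum_{p\in\PP^1}E_p$. Here $\Gamma$ is the
strict transform of $\PP^1\times\{o\}$, and $E_p$ collects the
exceptional curves over $(p,o)$ with their positive multiplicities. We
have $\Psi|_\Gamma=g_s$. Put
\[
 C_p=\Psi_*E_p,\qquad\Sigma_p=\Psi\bigl(\mu^{-1}(p,o)\bigr).
\]
The effective cycle $C_p$ is the \emph{bubble} over $p$.

\begin{lemma}\label{lem:bubbles}
Every degeneration to $s$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
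\item The set $\Sigma_p$ is connected and contains $g_s(p)$. If
$p\notin\Supp B_s$, it is a point and $C_p=0$. If $p\in\Supp B_s$, then
$C_p\neq0$, and $\Sigma_p=\Supp C_p$ is a union of rational curves.
\item For every $\Q$-Cartier divisor $L$ on $X$ and every $f\in W$,
\[
 \deg f^*L=\deg g_s^*L+\sum_pL\cdot C_p.
\]
\item If $a\in\C$, and $Z\subset X$ is a closed set with $f(a)\in Z$ for
all $f\in W$, then $\Sigma_0\cap Z\neq\varnothing$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The fiber $\mu^{-1}(p,o)$ is a point or a connected union of rational
curves, and it meets $\Gamma$. If $p\notin\Supp B_s$, then $\Phi$ is
regular at $(p,o)$. Let $p\in\Supp B_s$, and suppose that $\Sigma_p$ is a
point, say with nonzero $j$th coordinate. The functions $s_i/s_j$ are
then regular near $\mu^{-1}(p,o)$, and hence near $(p,o)$ by normality.
The common zero set of the $s_i$ near $(p,o)$ is thus the curve
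$\{s_j=0\}$. This contradicts its finiteness.

(ii) The degree of $\Psi^*L$ is the same on all fibers of $S\to T$.

(iii) The section $\tau\mapsto(t(\tau)a,\tau)$ lifts to a section
$\sigma:T\to S$ with $\sigma(o)\in\mu^{-1}(0,o)$. For $\tau\neq o$ we
have $f_\tau=f^{t(\tau)}$ for some $f\in W$, so
$\Psi(\sigma(\tau))=f(a)\in Z$. Hence $\Psi(\sigma(o))\in Z$.
\end{proof}

\subsection{The degree bound and the connecting curve}

\begin{proposition}\label{prop:bound}
Let $X$ be a Fano manifold. Let $W$ be a family of maps of degree $d$
such that $\ev_\infty:W\to X$ is dominant, and write $\dim W=d+n-c$. For
general $s\in V$, every degeneration to $s$ satisfies
\[
 \deg C_0\leq c.
\]
If equality holds for one such degeneration, then $s\mapsto g_s(0)$ is a
dominant map $V\to X$.
\end{proposition}

\begin{proof}
Shrink $V$ so that the number $b$ of points in $\Supp B_s\setminus\{0\}$
is constant. Let $G\subset\Hom(\PP^1,X)$ be the closure of
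$\{g_s:s\in V\}$. Effective divisors of degree $l$ with $b$ support
points other than $0$ form a set of dimension at most $b$. By
Lemmas~\ref{lem:component} and~\ref{lem:dominant},
\begin{equation}\label{eq:count}
 d+n-c=\dim V\leq\dim G+b\leq\deg g_s+n+b.
\end{equation}
Since $-K_X$ is an ample Cartier divisor, each nonzero bubble has degree
at least one. Lemma~\ref{lem:bubbles} gives
\[
 d=\deg g_s+\sum_p\deg C_p\geq\deg g_s+\deg C_0+b.
\]
Together with \eqref{eq:count}, this yields $\deg C_0\leq c$.

Equality forces $\dim G=\deg g_s+n$. Then $G$ contains a neighborhood in
$\Hom(\PP^1,X)$ of a free map, and $\ev_0$ is smooth there.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:two-points}]
Choose a point of each $Z_i$ and a very free curve through these points.
Let $W$ be a family given by Lemma~\ref{lem:initial}, so that
$c=\sum_i\codim Z_i$. Take a degeneration to a general $s\in V$. By
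Lemma~\ref{lem:bubbles}, the set $\Sigma_0$ is connected and meets every
$Z_i$. It is not a point, because the $Z_i$ have no common point. Hence
$C=\Sigma_0$ is a union of rational curves, and
$\deg C\leq\deg C_0\leq c$.

For two points we have $c=2n$, and a shortest sequence of components of
$C$ that joins them is the required chain. The area bounds follow from
\eqref{eq:area-degree}. Optimality is shown in Remark~\ref{rem:sharp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fiber}]
By Chow's theorem $F$ is algebraic. Let $Z$ be a component of $F$ of
codimension $k$. Shrink $Y$ to a coordinate ball centered at $y_0$, and
$N$ to its inverse image. Let $N_0$ be the connected component of $N$
that contains $Z$. Since $F\neq X$, some coordinate $h:N\to\C$ of $q$ is
not identically zero on $N_0$. It vanishes on $F$.

Apply Lemma~\ref{lem:initial} with $r=1$. We obtain a component $W'$ of
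the space of very free maps with $f(0)\in Z$, of dimension $d+n-k$. The
connected group of automorphisms of $\PP^1$ fixing $0$ preserves $W'$.
Hence $\ev_z:W'\to X$ is dominant for every $z\neq0$. For $f\in W'$,
expand
\[
 h(f(z))=\sum_{j\geq1}\theta_j(f)z^j
\]
near $z=0$. Each $\theta_j$ is a regular function on $W'$. Indeed, the
restriction of $h$ to the projective scheme defined by
$\mathcal I_Z^{j+1}$ is algebraic by GAGA, and the universal map sends
$W'\times\operatorname{Spec}\C[z]/(z^{j+1})$ into that scheme.

Some $\theta_j$ is not identically zero. Otherwise, for a small
$z\neq0$, the map $\ev_z$ would send a nonempty Euclidean open subset of
$W'$ into $N_0\cap\{h=0\}$, contrary to dominance. Fix such a $j$. Since
$\theta_j(f^t)=t^{-j}\theta_j(f)$ and $f^t(\infty)=f(\infty)$, the
hypersurface $\{\theta_j=1\}$ has the same image under $\ev_\infty$ as
$\{\theta_j\neq0\}$. Let $W$ be a component of this hypersurface on which
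$\ev_\infty$ is dominant. Proposition~\ref{prop:bound} applies with
$c=k+1$. It gives a degeneration with $\deg C_0\leq k+1$, and
$\Sigma_0$ meets $Z$.

Suppose that $\Sigma_0\subset F$. Since $\mu$ is proper, $h\circ\Phi$ is
then defined on a punctured Euclidean neighborhood of $(0,o)$. It extends
holomorphically across this point by Hartogs' theorem. But its $j$th
Taylor coefficient in $z$ at $(0,\tau)$ is $t(\tau)^{-j}$, which is
unbounded as $\tau\to o$. Thus $\Sigma_0\not\subset F$. As $\Sigma_0$ is
connected and meets $F$, one of its components is a rational curve that
meets $F$ and is not contained in $F$.
\end{proof}

\begin{remark}\label{rem:sharp}
The following examples are products of projective spaces. They carry
metrics with $\Ric(\omega)=\kappa\omega$, for which
\eqref{eq:area-degree} is an equality. So they show that the area bounds,
as well as the degree bounds, are optimal.

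Given $1\leq c_1\leq c_2\leq n$, choose a hyperplane $H$ and a point
$x\notin H$ in $\PP^{c_2-c_1+1}$. In
$X=\PP^{c_2-c_1+1}\times(\PP^1)^{c_1-1}\times\PP^{n-c_2}$, the
subvarieties
\[
 Z_1=H\times\{0\}^{c_1-1}\times\PP^{n-c_2},\qquad
 Z_2=\{x\}\times\{\infty\}^{c_1-1}\times\PP^{n-c_2}
\]
have codimensions $c_1$ and $c_2$. A connected curve meeting both has
nonconstant projection to each of the first $c_1$ factors. Its degree is
at least $(c_2-c_1+2)+2(c_1-1)=c_1+c_2$. The case $c_1=c_2=n$ is that of
two points.

In $X=(\PP^{r-1})^k$, take $r$ points whose projections span each factor.
A connected curve spanning $\PP^{r-1}$ has projective degree at least
$r-1$. A connected curve through the $r$ points therefore has degree at
least $kr(r-1)=rn$.

For Theorem~\ref{thm:fiber}, take the projection
$\PP^k\times\PP^{n-k}\to\PP^k$. Every curve that it does not contract has
degree at least $k+1$.
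\end{remark}

\section{Single spheres and the anticanonical volume}\label{sec:volume}

We now turn a short chain into an irreducible curve, one link at a time.
In this section $X$ is a Fano manifold, and $\Hom(\PP^1,X;0\mapsto p)$
denotes the scheme of maps with $f(0)=p$.

\subsection{Rigid chains and comb smoothing}

We use Mori's two-point bend-and-break
lemma~\cite[Proposition~3.2]{Debarre}. Let $u:\PP^1\to X$ be nonconstant,
and suppose that the maps agreeing with $u$ at $0$ and $\infty$ form a
scheme of dimension at least two at $u$. Then $u_*\PP^1$ is numerically
equivalent to a connected effective cycle of rational curves through
$u(0)$ and $u(\infty)$ that is reducible or nonreduced.

\begin{lemma}\label{lem:rigid}
For distinct $x,y\in X$, there are points $y=p_0,p_1,\ldots,p_\ell=x$ and
nonconstant maps $u_i:\PP^1\to X$ with $u_i(\infty)=p_{i-1}$ and
$u_i(0)=p_i$ such that
\[
 \sum_{i=1}^\ell\deg u_i\leq2n,\qquad
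 \dim_{u_i}\Hom(\PP^1,X;0\mapsto p_i)\leq n+1.
\]
\end{lemma}

\begin{proof}
Consider chains of rational curves from $y$ to $x$ whose $i$th link
contains distinct points $p_{i-1}$ and $p_i$. Choose one of least total
degree and, among those, one with the most links. Its degree is at most
$2n$ by Theorem~\ref{thm:two-points}. Let the $u_i$ be the normalizations
of the links, suitably parametrized.

If the second inequality failed for some $i$, fixing also the value at
$\infty$ would leave dimension at least two. The cycle given by
bend-and-break contains a chain from $p_{i-1}$ to $p_i$. This chain
either has degree less than $\deg u_i$, or has the same degree and at
least two links. Substituting it for the $i$th link contradicts our
choice.
\end{proof}

The next lemma is a form of the comb smoothing theorem of Koll\'ar,
Miyaoka, and Mori; see~\cite[II.7.9]{Kollar}. We include the proof
because the number of teeth matters.

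\begin{lemma}\label{lem:comb}
Let $\Omega\subset X$ be open. Let $u,v:\PP^1\to X$ be maps such that $v$
is free, $v(0)=u(\infty)$, and $v(\infty)\in\Omega$. Put $p=u(0)$, and
let $k\geq1$ be an integer with
\[
 \deg u+k>\dim_u\Hom(\PP^1,X;0\mapsto p).
\]
Then there is a map $w:\PP^1\to X$ with $w(0)=p$, $w(\infty)\in\Omega$,
and $\deg w\leq\deg u+k\deg v$.
\end{lemma}

\begin{proof}
The map $\ev_0$ is smooth, and hence open, near $v$. We can therefore
find distinct $a_1,\ldots,a_k\in\C^*$ and free maps $v_j$ of degree
$\deg v$ with $v_j(0)=u(a_j)$ and $v_j(\infty)\in\Omega$.

Let $\cC\to\C^k$ be the blow-up of $\PP^1\times\C^k$ along the disjoint
subvarieties $\{z=a_j,\ t_j=0\}$. It is a flat family of nodal curves of
genus zero. The fiber $\cC_t$ consists of a handle $\PP^1$ with a tooth
attached at $a_j$ for each $j$ with $t_j=0$. Let $\sigma_0$ be the
section $z=0$. Over a neighborhood of the origin, the section
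$z=a_j+t_j$ lifts to a section $\sigma_j$ of $\cC$. It meets the $j$th
tooth of $\cC_0$ away from the node, and it lies on the handle when
$t_j\neq0$. Parametrize that tooth so that the node is $0$ and
$\sigma_j(0)$ is $\infty$. The maps $u,v_1,\ldots,v_k$ then glue to a map
$\phi:\cC_0\to X$.

Let $M\to\C^k$ be the scheme of maps $\cC_t\to X$ that send $\sigma_0(t)$
to $p$. The relative dimension estimate~\cite[II.1.7]{Kollar} gives
\[
 \dim_\phi M\geq\chi(\phi^*T_X)-n+k=\deg u+k\deg v+k.
\]
With its value at the node fixed, each free tooth moves in dimension
$\deg v$. The fiber $M_0$ over the origin thus satisfies
\[
 \dim_\phi M_0\leq\dim_u\Hom(\PP^1,X;0\mapsto p)+k\deg v<\dim_\phi M.
\]
Hence every neighborhood of $\phi$ contains a map $\phi':\cC_t\to X$ with
$t\neq0$, and we may require $\phi'(\sigma_j(t))\in\Omega$ for
$1\leq j\leq k$. Let $w$ be the restriction of $\phi'$ to the handle.
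Then $w(0)=p$, and the image of $w$ meets $\Omega$ because some $t_j$ is
nonzero. The remaining teeth have nonnegative degree, so
$\deg w\leq\deg u+k\deg v$. A reparametrization fixing $0$ gives
$w(\infty)\in\Omega$.
\end{proof}

\subsection{Upper and lower bounds}

For each integer $\Lambda$ there is a dense open set $U_\Lambda\subset X$
such that every map of degree at most $\Lambda$ whose image meets
$U_\Lambda$ is free. Indeed, the nonfree maps of degree at most $\Lambda$
form finitely many families, stable under reparametrization, and none of
them is dominant by Lemma~\ref{lem:dominant}.

Suppose that a very free curve of degree at most $\Lambda$ passes through
$x$. Its deformations through $x$ cover a dense subset of $X$. Every
$D\in|-mK_X|$ therefore satisfies $\mult_xD\leq m\Lambda$. Sections of
$-mK_X$ are thus determined by their $m\Lambda$-jets at $x$, so
$h^0(-mK_X)\leq\binom{m\Lambda+n}{n}$. Letting $m\to\infty$ gives the
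classical estimate
\begin{equation}\label{eq:volume}
 (-K_X)^n\leq\Lambda^n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Put $\Lambda=(n+1)^{2n}$ and fix $x\in X$. Let $\Omega\subset U_\Lambda$
be any nonempty open set, choose $y\in\Omega\setminus\{x\}$, and take the
chain of Lemma~\ref{lem:rigid}. Write $e_i=\deg u_i$ and
\[
 d_0=0,\qquad d_i=\sum_{0\leq j<e_1+\cdots+e_i}(n+1)^j.
\]
Then $e_i+(n+1)d_{i-1}\leq d_i\leq\Lambda$.

We construct maps $w_i$ with $w_i(0)=p_i$, $w_i(\infty)\in\Omega$, and
$\deg w_i\leq d_i$. Let $w_0$ be the constant map with value $y$. Once
$w_{i-1}$ is constructed, it is free, because it meets $U_\Lambda$.
Lemma~\ref{lem:comb}, applied with $u=u_i$, $v=w_{i-1}$, and $k=n+1$,
gives $w_i$.

The last map $w_\ell$ joins $x$ to $\Omega$. Since $\Omega$ was
arbitrary, $\ev_\infty$ has dense image on the space of maps of degree at
most $\Lambda$ with $f(0)=x$. This space has finitely many components, so
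one of them is dominant. Its general member is very free by
Lemma~\ref{lem:dominant}. The volume bound follows from
\eqref{eq:volume}.

For the lower bounds we use a tower of projective bundles, in the manner
of Debarre's examples of large degree~\cite[Chapter~5]{Debarre}. Let
$X_0$ be a point and $L_0=0$. Let
\[
 X_j=\PP\bigl(\cO\oplus\cO\oplus\cO(2L_{j-1})\bigr)\longrightarrow X_{j-1}
\]
be the bundle of one-dimensional quotients, with tautological class
$L_j$. We omit pullbacks. Each $L_j$ is globally generated and relatively
ample, and $-K_{X_j}=3L_j-2L_{j-1}-K_{X_{j-1}}$. Hence
\[
 -K_{X_k}=3L_k+L_{k-1}+\cdots+L_1.
\]
This class is globally generated and positive on every curve, so $X_k$ is
a Fano manifold of dimension $2k$.

A very free curve $f$ is not contracted by the smooth morphism
$X_k\to X_1=\PP^2$, so $\deg f^*L_1\geq1$. It has nonnegative degree on
the effective classes $L_j-2L_{j-1}$. Thus
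$\deg f\geq3\cdot2^{k-1}\geq2^k$. The relation $L_j^2(L_j-2L_{j-1})=0$ on
$X_j$ gives $L_j^{2j}=4^{j-1}L_{j-1}^{2j-2}$, and therefore
\[
 (-K_{X_k})^{2k}\geq9^kL_k^{2k}=9^k2^{k(k-1)}\geq2^{k^2}.
\]
For $n=2k+1$, use $X_k\times\PP^1$.
\end{proof}

\section{Singular targets and boundary divisors}\label{sec:klt}

For a klt pair, bubbles can have fractional degree, and a principal map
through the singular locus can move in more dimensions than its degree
predicts. We count its deformations on a log resolution. The fractional
contributions at each source point then add up to an integer.

\begin{lemma}\label{lem:log}
Let $X'$ be a projective manifold of dimension $n$, and let $R\subset X'$
be a reduced divisor with simple normal crossings. Let $G$ be a family of
maps to $X'$ with $\ev_\infty$ dominant. For general $g\in G$,
\[
 \dim G\leq n-\deg g^*(K_{X'}+R)+\#\bigl(g^{-1}(R)\setminus\{0\}\bigr).
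\]
\end{lemma}

\begin{proof}
Work in a Euclidean neighborhood of a general point of $G$. There
$g^{-1}(R)$ consists of distinct points $p_k(g)\in\C$ that depend
holomorphically on $g$, and the contact orders with the components of $R$
are constant. Each $p_k$ is identically zero or nowhere zero. If $y$ is a
local equation of a component of $R$, then near $p_k$ the function
$y\circ g$ is a unit times a fixed power of $z-p_k(g)$.

Let $\xi\in T_gG\subset H^0(g^*T_{X'})$. Differentiating this expression
shows that
\[
 \xi+dp_k(\xi)\,dg(\partial_z)\qquad\text{and}\qquad
 (z-p_k)\,dg(\partial_z)
\]
are sections of $g^*T_{X'}(-\log R)$ near $p_k$. Let
$\mathcal E\subset g^*T_{X'}$ be the sheaf obtained from
$g^*T_{X'}(-\log R)$ by adjoining $dg(\partial_z)$ to the stalk at each
$p_k\neq0$. Each such point raises the degree by at most one, and
$T_gG\subset H^0(\mathcal E)$. By dominance, these sections generate
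$\mathcal E$ at $\infty$. Hence $\mathcal E$ is globally generated, and
$\dim G\leq h^0(\mathcal E)=n+\deg\mathcal E$.
\end{proof}

We also need a specialization principle. On a projective variety,
consider the $r$-tuples of points that are all equal or lie on a
connected union of rational curves of degree at most a given number,
measured by an ample or K\"ahler class. They form a closed set, and the
same is true for a strict bound. Indeed, this set is the image of
finitely many spaces of $r$-pointed stable maps of genus zero, and these
spaces are projective~\cite{FP}.

\begin{proof}[Proof of Theorem~\ref{thm:klt}]
(i) Apply Lemma~\ref{lem:initial} to $X_\reg$. It gives a family $W$ of
maps to $X_\reg$ with $\dim W=d+n-c$, where $c=\sum_i\codim Z_i$ and
\begin{equation}\label{eq:klt-degree}
 d=\deg f^*L+\deg f^*\Delta.
\end{equation}
Let $V$ be as in Lemma~\ref{lem:component}.

Choose a log resolution $\pi:X'\to X$ and write
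$K_{X'}+\Delta'=\pi^*(K_X+\Delta)$. Let $R$ be the reduced sum of the
exceptional divisors and the components of the strict transform of
$\Delta$. The klt condition says that $A=R-\Delta'$ has a positive
coefficient along every component of $R$. Moreover,
$-(K_{X'}+R)=\pi^*L-A$.

For general $s\in V$, the principal map $g=g_s$ satisfies
$g(\infty)\notin\pi(R)$, so it has a unique lift $g'$ to $X'$. After
shrinking $V$, these lifts vary algebraically, since a rational map from
a smooth variety to $X'$ is defined in codimension one. Put
\[
 P=\bigl(\Supp B_s\cup g'^{-1}(R)\bigr)\setminus\{0\}.
\]
Lemma~\ref{lem:log} bounds the dimension of the family of lifts. Once
$g'$ is fixed, only the base points outside $g'^{-1}(R)\cup\{0\}$
contribute parameters. In place of \eqref{eq:count} we obtain
\begin{equation}\label{eq:klt-count}
 d+n-c\leq n+\deg g^*L-\deg g'^*A+\#P.
\end{equation}

Take a degeneration to $s$. After shrinking $T$ and blowing up further,
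we may assume that no $f_\tau$ has image in $\pi(R)$, and that
$\Psi=\pi\circ\Psi'$ for a morphism $\Psi':S\to X'$. Let $D$ be the
closure in $\PP^1\times T$ of the pullback of $\Delta$ to
$\PP^1\times(T\setminus\{o\})$. For $p\in\PP^1$, set
\[
 \delta_p=\ord_p\bigl(D|_{\PP^1\times\{o\}}\bigr),\qquad
 \alpha_p=\ord_pg'^*A,\qquad
 \nu_p=L\cdot C_p+\delta_p+\alpha_p.
\]
All three summands of $\nu_p$ are nonnegative, and $\nu_p>0$ for
$p\in P$. By \eqref{eq:klt-degree} and Lemma~\ref{lem:bubbles}(ii), we
have $d=\deg g^*L+\sum_p(L\cdot C_p+\delta_p)$. Thus
\eqref{eq:klt-count} becomes
\begin{equation}\label{eq:local-sum}
 \sum_p\nu_p\leq c+\#P.
\end{equation}

We claim that each $\nu_p$ is an integer. Put $\Theta=\Psi'^*\Delta'$;
its support does not contain $\Gamma$. Over $X_\reg$ the divisor
$\Delta'-\pi^*\Delta$ is integral, so $\mu_*\Theta-D$ is integral. The
pullback of $\PP^1\times\{o\}$ to $S$ is $\Gamma+\sum_pE_p$. The
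projection formula over the point $(p,o)$ therefore gives
\[
 \Theta\cdot E_p+\ord_pg'^*\Delta'
 =\ord_p\bigl(\mu_*\Theta|_{\PP^1\times\{o\}}\bigr)
 \equiv\delta_p\pmod{\Z}.
\]
Since $K_{X'}$ and $R$ are Cartier, we also have
$L\cdot C_p\equiv-\Theta\cdot E_p$ and
$\alpha_p\equiv-\ord_pg'^*\Delta'$ modulo $\Z$. This proves the claim.

It follows that $\nu_p\geq1$ for $p\in P$, and \eqref{eq:local-sum} gives
$\nu_0\leq c$. The divisor $f_\tau^*\Delta$ has order at least
$\mult_{Z_i}\Delta$ at $t(\tau)a_i$. These points are distinct and tend
to $0$, so $\delta_0\geq\sum_i\mult_{Z_i}\Delta$. Hence
\[
 L\cdot C_0\leq c-\sum_i\mult_{Z_i}\Delta.
\]
By Lemma~\ref{lem:bubbles}, $C=\Sigma_0$ is the required curve.

(ii) Compose a very free curve in $X_\reg$ with a self-map of $\PP^1$ of
degree $r$. The result has very free deformations in $X_\reg$ through $r$
general points. Part (i) proves the assertion for such points, and
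specialization gives it for all $r$-tuples.
\end{proof}

\section{Applications}\label{sec:applications}

The \emph{pseudoindex} $\iota_X$ of a Fano manifold is the least degree
of a rational curve on $X$. For $X=\PP^n$, the first assertion below is
the projective dimension theorem. The third may be compared with the
result of Hwang and Kebekus~\cite{HwangKebekus} on chains of two lines on
prime Fano manifolds of index greater than $2n/3$. Here no assumption is
made on the Picard group or on an embedding.

\begin{corollary}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Subvarieties whose codimensions add up to less than $\iota_X$ have
a common point.
\item Any two points are joined by a chain of at most $2n/\iota_X$
rational curves.
\item If $\iota_X>2n/3$, then $X$ contains a very free rational curve of
degree at most $2n$, and $(-K_X)^n\leq(2n)^n$.
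\end{enumerate}
\end{corollary}

\begin{proof}
Assertions (i) and (ii) are immediate from Theorems~\ref{thm:main}
and~\ref{thm:two-points}. For (iii), fix $x\in U_{2n}$ and a nonempty
open set $\Omega\subset U_{2n}$. A point of $\Omega\setminus\{x\}$ is
joined to $x$ by at most two rational curves of total degree at most
$2n$. Each of them meets $U_{2n}$ and is therefore free. If there are
two, Lemma~\ref{lem:comb} applies with $k=1$. In either case, one map of
degree at most $2n$ joins $x$ to $\Omega$. Since $\Omega$ is arbitrary,
Lemma~\ref{lem:dominant} and \eqref{eq:volume} complete the proof.
\end{proof}

Theorem~\ref{thm:two-points} resembles Myers's diameter estimate, and its
equality case is also restrictive.

\begin{proposition}\label{prop:equality}
Let $X$ be a Fano manifold of dimension $n$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item Suppose that some two distinct points are not joined by any chain
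of rational curves of degree less than $2n$. Then three general points
lie on a rational curve $f:\PP^1\to X$ with
$f^*T_X\simeq\cO(2)^{\oplus n}$.
\item Suppose that $\omega$ satisfies \eqref{eq:ricci}, and that some two
distinct points are not joined by any chain of rational curves of area
less than $4\pi n/\kappa$. Then the conclusion of \textup{(i)} holds, and
$\Ric(\omega)=\kappa\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Call two distinct points \emph{distant} if no chain of degree less
than $2n$ joins them. By specialization, distant pairs form a nonempty
open subset of $X\times X$. Fix a distant pair $x,y$, and carry out the
proof of Theorem~\ref{thm:main} with $Z_1=\{x\}$ and $Z_2=\{y\}$.
Equality holds in Proposition~\ref{prop:bound}. We may therefore choose
$s$ so that $x'=g_s(0)$ is a general point of $X$, distant from both $x$
and $y$.

The curve $\Sigma_0$ has degree $2n$ and contains $x,y,x'$. If it were
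reducible, it would be a union of two connected curves of smaller degree.
One of them would contain two of the three points, which is impossible.
Thus $\Sigma_0$ is irreducible. It follows that evaluation at
$0,1,\infty$ is dominant on some family of maps of degree $2n$. For a
general member $f$, the sections of $f^*T_X$ take arbitrary values at
three points. All $n$ summands then have degree at least two, and their
degrees add up to $2n$.

(ii) By \eqref{eq:area-degree}, part (i) applies. By specialization, the
curve $f$ through general points has area at least $4\pi n/\kappa$. Hence
$\int_{\PP^1}f^*(\Ric(\omega)-\kappa\omega)\leq0$. The semipositive form
$\Ric(\omega)-\kappa\omega$ thus vanishes on the tangent vectors of $f$
and of all its deformations. Since $H^1(f^*T_X(-2))=0$, these vectors
contain a dense open subset of $T_X$. So the form is zero.
\end{proof}

Products of projective lines and smooth quadrics satisfy the hypothesis
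of (i). We leave open whether the compact Hermitian symmetric spaces of
tube type are the only examples.

\begin{thebibliography}{99}

\bibitem{ACO}
M.~Andreatta, E.~Chierici, and G.~Occhetta,
\emph{Generalized Mukai conjecture for special Fano varieties},
Cent. Eur. J. Math. \textbf{2} (2004), 272--293.

\bibitem{Campana}
F.~Campana, \emph{Connexit\'e rationnelle des vari\'et\'es de Fano},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{25} (1992), 539--545.

\bibitem{Debarre}
O.~Debarre, \emph{Higher-dimensional algebraic geometry},
Universitext, Springer, New York, 2001.

\bibitem{DGX}
Y.-H.~Du, B.~Guo, and S.-Y.~Xie,
\emph{Analytic construction of rational curves on Fano manifolds},
arXiv:2609.11612.

\bibitem{FJLR}
O.~Fujino, E.~Jovinelly, B.~Lehmann, and E.~Riedl,
\emph{A characterization of projective space via lengths of extremal
rays}, arXiv:2602.22192.

\bibitem{FP}
W.~Fulton and R.~Pandharipande,
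\emph{Notes on stable maps and quantum cohomology},
Algebraic geometry (Santa Cruz, 1995), Proc. Sympos. Pure Math., vol.~62,
Part~2, Amer. Math. Soc., 1997, 45--96.

\bibitem{FW}
W.~Fulton and C.~Woodward,
\emph{On the quantum product of Schubert classes},
J. Algebraic Geom. \textbf{13} (2004), 641--661.

\bibitem{Givental}
A.~Givental, \emph{Equivariant Gromov--Witten invariants},
Internat. Math. Res. Notices (1996), no.~13, 613--663.

\bibitem{HwangKebekus}
J.-M.~Hwang and S.~Kebekus,
\emph{Geometry of chains of minimal rational curves},
J. Reine Angew. Math. \textbf{584} (2005), 173--194.

\bibitem{JLR1}
E.~Jovinelly, B.~Lehmann, and E.~Riedl,
\emph{Optimal bounds in Bend-and-Break}, preprint, 2025.

\bibitem{JLR2}
E.~Jovinelly, B.~Lehmann, and E.~Riedl,
\emph{Finding large families of rational curves through Bend-and-Break},
arXiv:2608.27696.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties},
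Ergeb. Math. Grenzgeb. (3), vol.~32, Springer, Berlin, 1996.

\bibitem{KMMFano}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori,
\emph{Rational connectedness and boundedness of Fano manifolds},
J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem{KMMRC}
J.~Koll\'ar, Y.~Miyaoka, and S.~Mori,
\emph{Rationally connected varieties},
J. Algebraic Geom. \textbf{1} (1992), 429--448.

\bibitem{LSWZ}
Y.~Li, H.~Sun, Z.~Wang, and X.~Zhou,
\emph{Disc functionals and rational curves}, arXiv:2611.30833.

\bibitem{Mori1979}
S.~Mori, \emph{Projective manifolds with ample tangent bundles},
Ann. of Math. (2) \textbf{110} (1979), 593--606.

\bibitem{Nadel}
A.~M.~Nadel,
\emph{The boundedness of degree of Fano varieties with Picard number
one}, J. Amer. Math. Soc. \textbf{4} (1991), 681--692.

\bibitem{Xu}
Z.~Xu, \emph{Free rational curves on singular Fano varieties},
arXiv:2611.30137.

\bibitem{Yau1978}
S.-T.~Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold
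and the complex Monge--Amp\`ere equation,~I},
Comm. Pure Appl. Math. \textbf{31} (1978), 339--411.

\bibitem{Yau1982}
S.-T.~Yau, \emph{Survey on partial differential equations in differential
geometry}, Seminar on Differential Geometry, Ann. of Math. Stud.,
vol.~102, Princeton Univ. Press, 1982, 3--71.

\bibitem{Zhang}
Q.~Zhang, \emph{Rational connectedness of log $\Q$-Fano varieties},
J. Reine Angew. Math. \textbf{590} (2006), 131--142.

\end{thebibliography}

\end{document}
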